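\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,tikz-cd}
\usepackage[colorlinks=true,linkcolor=purple,citecolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{maintheorem}{Theorem}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}

\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\DR}{\mathsf{DR}}
\newcommand{\ev}{\mathsf{ev}}
\newcommand{\Asym}{\mathsf{Asym}}
\newcommand{\Tr}{\mathsf{Tr}}
\newcommand{\m}{\mathsf m}
\newcommand{\bt}{\mathbf t}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\CC}{\mathbb C}
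\newcommand{\NN}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\AAA}{\mathbb A}

\begin{document}

\title{Refined vertices and a mirror theorem in all genera}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a mirror theorem in all genera for the descendant Gromov--Witten invariants with a $\lambda_g$ class of every smooth semi-projective toric variety. The formula multiplies each term of the genus zero hypergeometric series by a logarithmic vertex contribution, continued polynomially in the number of ends. For surfaces this vertex is the refined multiplicity of Blechman and Shustin, which therefore determines the $\lambda_g$ descendant theory of every rational surface. We also show that the $\lambda_g$ theory of a Landau--Ginzburg model of dimension two is the heat trace of its quantised potential. The main new ingredient is a description of these theories by Bohr--Sommerfeld sums.
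\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

We compute the descendant Gromov--Witten theory of a toric variety $X$ with an insertion of $\lambda_g$, the top Chern class of the Hodge bundle. These are invariants of the local geometry $X\times\AAA^1$. When $X$ is a surface, their logarithmic counterparts with stationary insertions are refined counts of tropical curves, by work of Bousseau \cite{Bou} and of Kennedy-Hunt, Shafi and Urundolil Kumaran \cite{KSU}. We show that the contribution of a single vertex to such a count is the exact higher genus correction to Givental's hypergeometric series. The statement holds in every dimension and for arbitrary insertions.

Let $X$ be a smooth semi-projective toric variety of dimension $r$. Choose a finite set $S$ of lattice points in the support of its fan which contains the ray generators. Write $D_b$ for the toric divisor of a ray generator $b$, and set $D_b=0$ for the other $b\in S$. We compare two series.

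\begin{enumerate}[(1)]
\item The \emph{$J$-function} $J_X(\bt)$ collects, with weight $u^{2g}$, the equivariant invariants
\[
\int_{[\Mbar_{g,n}(X,d)]^{\mathrm{vir}}}(-1)^g\lambda_g\prod_{i=1}^n\psi_i^{k_i}\,\ev_i^\star(\gamma_i).
\]
The genus, the degree, the exponents $k_i$ and the classes $\gamma_i$ are all arbitrary.
\item Vectors $v_1,\dots,v_N\in\ZZ^r$ with sum zero have a \emph{vertex contribution}
\[
\m_g(v_1,\dots,v_N)=\int_{\Mbar_{g,N+1}}(-1)^g\lambda_g\,\psi_0^{N-2-(r-2)g}\prod_{j=1}^r\DR_g(0,v_1^j,\dots,v_N^j).
\]
If each $b\in S$ occurs $n_b$ times among the $v_i$, this number is a polynomial in $\mathbf n=(n_b)$. We write $\m(\mathbf n)=\sum_gu^{2g}z^{(r-2)g}\m_g(\mathbf n)$ and define the \emph{refined $I$-function}
\begin{equation}\label{eq:I}
I_X=z\sum_{\ell}Q^{d(\ell)}\;\m\Big(\ell+\frac Dz\Big)\prod_{b\in S}y_b^{\ell_b+D_b/z}\,\frac{\prod_{c\leq0}(D_b+cz)}{\prod_{c\leq\ell_b}(D_b+cz)}.
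\end{equation}
The sum runs over the integral linear relations $\ell$ among the elements of $S$.
\end{enumerate}

Section \ref{sec:statement} supplies the remaining notation for the next theorem.

\begin{maintheorem}\label{thm:A}
Let $z+\bt(-z)$ be the polynomial part of $I_X$. Then
\[
J_X(\bt)=I_X.
\]
As $S$ and $y$ vary, this identity determines the whole function $J_X$.
\end{maintheorem}

At $u=0$ this is the genus zero mirror theorem. The multiplier $\m$ depends only on the dimension. In genus $g$ it acts on the classical series as a differential operator of order at most $rg$ in the variables $\log y_b$. Applying the theorem to $X\times\AAA^k$ gives all Hodge integrals on $X$ which contain $\lambda_g$ as a factor.

For $r=2$ the vertex was evaluated in \cite{KSU}. With $q=e^{iu}$, it is the average of $q^{\mathrm{area}}$ over the closed paths with steps $v_1,\dots,v_N$. Up to normalisation, this is the multiplicity of Blechman and Shustin \cite{BS}.

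\begin{maincorollary}\label{cor:B}
The $\lambda_g$ descendant invariants of every smooth projective rational surface are determined by the Blechman--Shustin multiplicity through \eqref{eq:I}. For a toric del Pezzo surface with toric divisors $D_i$ no change of variables is needed:
\[
J_X(0)=z\sum_dQ^d\,\m\Big(D\cdot d+\frac Dz\Big)\prod_i\frac{\prod_{c\leq0}(D_i+cz)}{\prod_{c\leq D_i\cdot d}(D_i+cz)}.
\]
\end{maincorollary}

Sums of $q^{\mathrm{area}}$ over closed paths are traces in the quantum torus. Our second theorem shows that this feature of dimension two does not depend on toric geometry.

\begin{maintheorem}\label{thm:C}
Let $\Omega$ be a cohomological field theory mirror to a Morse function $W$ on a symplectic surface, or to a weighted homogeneous plane curve singularity $W$. The values of the $\lambda_g$ $J$-function of $\Omega$ are the heat traces
\[
z\,\big[e^{-W/z}\exp_\star(\mathsf H/z)\,\tau\big]
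\]
of the deformations $\mathsf H$ of $W$. Here $\star$ is a star product, $\tau$ is its trace density, and the bracket is the class in twisted de Rham cohomology.
\end{maintheorem}

\subsection{Mirror theorems in higher genus}
The genus zero theory of a toric variety is described by one hypergeometric series \cite{Giv98,CCIT,Iri}. In higher genus the invariants can be computed by virtual localisation \cite{GP} or by the Givental--Teleman formula \cite{Giv01,Tel}. Both give sums over graphs, whose vertices are labelled by fixed points or by critical points of the mirror. Gu\'er\'e showed that a $\lambda_g$ insertion extends the reach of such methods to certain hypersurfaces and singularities \cite{Gue17,Gue19}. The content of Theorem \ref{thm:A} is that, in the presence of $\lambda_g$, the hypergeometric form of the answer persists in all genera.

\subsection{Relationship to literature}
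Our results meet three bodies of earlier work.
\[
\begin{tikzcd}
&\text{\cite{Giv98,Brown,CCIT,Iri}}\arrow[d,"(1)",no head]&\\
\text{\cite{BS,BR,KSU}}\arrow[r,"(2)",no head]&\text{Theorems \ref{thm:A} and \ref{thm:C}}\arrow[r,"(3)",no head]&\text{\cite{MM,ACDKV,Bou2,KSU2}}
\end{tikzcd}
\]
\begin{enumerate}[(1)]
\item The genus zero mirror theorem is an input. We also follow the method of Givental, Brown and Coates--Corti--Iritani--Tseng, who characterise $J$ by its poles and by a condition at each fixed point. The new work lies in the fixed point condition.
\item Kennedy-Hunt, Shafi and Urundolil Kumaran treat stationary insertions on a toric surface relative to its full boundary. They evaluate the vertex using the noncommutative KdV hierarchy of Buryak and Rossi. We use their formula to make Theorem \ref{thm:A} explicit for surfaces.
\item In the Nekrasov--Shatashvili limit of gauge and string theory, one obtains quantum periods from classical periods by applying differential operators \cite{MM,ACDKV}. For log Calabi--Yau surfaces, $\lambda_g$ invariants construct a quantisation of the mirror \cite{Bou2} and compute traces in it \cite{KSU2}. These works suggest the shape of Theorem \ref{thm:C}, but we do not use their results.
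\end{enumerate}

\subsection{Proof strategy: Bohr--Sommerfeld sums}
The $\lambda_g$ formula of Faber and Pandharipande \cite{FP} can be read as the Euler--Maclaurin formula. In this reading, the values of the $J$-function of a point are the expansions of the sums
\begin{equation}\label{eq:BSintro}
u\sum_{k\geq0}\exp\Big(-\frac1zE\big(u(k+\tfrac12)\big)\Big),
\end{equation}
where $E$ is an arbitrary function. Since $\lambda_g$ vanishes away from compact type, a semisimple theory is assembled from copies of the point along trees. A candidate for its $J$-function is correct if its stationary phase expansion at each critical point of the mirror has the form \eqref{eq:BSintro}.

In dimension two, a heat trace has this form because of the quantum Birkhoff normal form. In general dimension we use the theta divisor $\Theta$. The class $e^{\mu\Theta}$ is a sum over trees, and its $J$-function takes the form \eqref{eq:BSintro} after convolution with a Gaussian of variance proportional to $\mu$. We then let $\mu$ tend to infinity. In the limit, the convolution becomes an oscillatory integral and $e^{\mu\Theta}$ becomes a product of double ramification cycles.

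\begin{example}
For $\PP^2$ with hyperplane class $H$, Corollary \ref{cor:B} reads
\[
J_{\PP^2}(0)=z\sum_{d\geq0}Q^d\,\frac{\m(d+H/z)}{\prod_{k=1}^d(H+kz)^3}.
\]
Here $\m(d)$ averages $q^{\mathrm{area}}$ over paths with $d$ steps in each of the directions $(1,0)$, $(0,1)$ and $(-1,-1)$. Thus $\m(1)=\cos(u/2)$, and $\m(n)=1-n^2u^2/8+O(u^4)$. In genus one and degree one, the insertions $\psi H^2$, $\psi^2H$ and $\psi^3$ give $-\frac18$, $\frac18$ and $-\frac18$.

For $\AAA^2$ with weights $a,b$ and $z=1$, Proposition \ref{prop:surface} gives the genus two term
\[
\tfrac7{5760}\,a^2b^2-\tfrac1{2880}\,ab(a+b).
\]
This agrees with the known integrals of $\lambda_2\psi^2$ and $\lambda_2\lambda_1\psi$ over $\Mbar_{2,1}$.
\end{example}

\subsection{Future directions}
\subsubsection{Other Hodge classes}
Our argument needs the vanishing of $\lambda_g$ on graphs with loops. It does not give a formula for the insertions $\lambda_{g-g_0}$ with $g_0>0$, or for the theory without Hodge classes.

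\subsubsection{Higher dimensional vertices}
Each $\m_g$ is an explicit finite sum, but for $r\geq3$ we have no closed form for the sum over all genera. Such a formula would play the role of the Moyal exponential for a volume form in $r$ variables.

\section{Vertex contributions}\label{sec:vertex}

In this section we construct the multiplier $\m$.

\subsection{First definitions}
Let $v=(v_1,\dots,v_N)$ be vectors in $\ZZ^r$ and put $v_0=-\sum_{i=1}^Nv_i$. We call $v$ \emph{balanced} if $v_0=0$. Write $v^j=(v_0^j,\dots,v_N^j)$ for the row of $j$th coordinates. On the compact type locus of $\Mbar_{g,N+1}$ define
\[
\Theta(v)=\frac12\sum_{i=0}^N|v_i|^2\psi_i-\frac12\sum_\delta|v_\delta|^2\,\delta.
\]
Here $\delta$ runs over the boundary divisors and $v_\delta$ is the sum of the vectors on one side of the node.

For $r=1$ this is Hain's theta divisor. It satisfies $\Theta^g/g!=\DR_g$ and $\Theta^{g+1}=0$ on compact type, see \cite{Hain} and \cite[Section 2.1]{CJ}. In general $\Theta(v)=\sum_j\Theta(v^j)$, and so
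\begin{equation}\label{eq:nilp}
\frac{\Theta(v)^{rg}}{(rg)!}=\prod_{j=1}^r\DR_g(v^j),\qquad\Theta(v)^{rg+1}=0.
\end{equation}
Expanding the exponential as in \cite[Section 2.2]{CJ} gives Pixton's sum over stable trees
\begin{equation}\label{eq:exptheta}
e^{\mu\Theta(v)}=\sum_\Gamma\frac1{|\mathsf{Aut}\,\Gamma|}\,\iota_{\Gamma\star}\bigg[\prod_{i=0}^Ne^{\mu|v_i|^2\psi_i/2}\prod_{e}\frac{1-e^{\mu|v_e|^2(\psi_e+\psi_e')/2}}{\psi_e+\psi_e'}\bigg].
\end{equation}
The class $\lambda_g$ vanishes on the complement of the compact type locus. On the stratum of a tree it restricts to the product of the classes $\lambda_{g_V}$ of the vertices. We may therefore define
\[
\theta_{g,k}(v_1,\dots,v_N)=\int_{\Mbar_{g,N+1}}(-1)^g\lambda_g\,\frac{\Theta(v)^k}{k!}\,\psi_0^{2g-2+N-k},
\]
where negative powers of $\psi_0$ are zero. In genus zero we have $\theta_{0,k}=\delta_{k,0}$, and we keep this value for the unstable cases $N=0,1$.

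\subsection{Polynomiality}
For a non-zero multi-index $\alpha\in\NN^r$, let $p_\alpha=\sum_{i=1}^Nv_i^\alpha$ be the power sum.

\begin{lemma}\label{lem:poly}
There is a unique polynomial in the $p_\alpha$ which equals $\theta_{g,k}$ for all $N$. A polynomial in the $p_\alpha$ with $|\alpha|\geq2$ is determined by its values on balanced tuples.
\end{lemma}

\begin{proof}
For fixed $N$, the function $\theta_{g,k}$ is a symmetric polynomial of degree $2k$ in the vectors $v_i$. If $v_N=0$ then $\Theta(v)$ is pulled back along the map forgetting the last marking. The string equation gives
\[
\theta_{g,k}(v_1,\dots,v_{N-1},0)=\theta_{g,k}(v_1,\dots,v_{N-1}).
\]
Symmetric polynomials in $N$ vectors are generated by the power sums, and the power sums of bounded degree are algebraically independent for large $N$. This proves the first claim.

Subtracting its mean from a tuple of rational vectors leaves a balanced tuple. The power sums of degree at most $k$ of the original tuple are polynomials in the mean and in the power sums of degrees $2,\dots,k$ of the balanced one. Counting transcendence degrees shows that the latter are independent for large $N$.
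\end{proof}

\begin{definition}
The \emph{vertex contribution} $\m_g$ is the polynomial obtained from $\theta_{g,rg}$ by setting $p_\alpha=0$ for $|\alpha|=1$. For elements $\mathbf n=(n_b)_{b\in S}$ of a commutative $\QQ$-algebra, put
\[
\m(\mathbf n)=\sum_{g\geq0}u^{2g}z^{(r-2)g}\,\m_g\Big|_{p_\alpha=\sum_bn_bb^\alpha}.
\]
\end{definition}

By \eqref{eq:nilp}, this agrees on balanced tuples with the integral in the introduction. For its interpretation as a logarithmic invariant with one point insertion, see \cite{RU} and \cite[Section 4]{KSU}. It can be computed from \eqref{eq:exptheta} and formula \eqref{eq:lambdag} below.

\subsection{The vertex of a surface}
Let $r=2$ and $q=e^{iu}$. For a balanced tuple of $N\geq3$ non-zero vectors, \cite[Sections 5 and 6]{KSU} gives
\begin{equation}\label{eq:KSU}
\sum_{g\geq0}u^{2g}\m_g(v)=\frac1{N!}\sum_{\pi\in S_N}q^{\frac12\sum_{j<k}v_{\pi(j)}\wedge v_{\pi(k)}}.
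\end{equation}
We extend this to unbalanced tuples, which occur in the equivariant theory. Let $B$ be the function of period one which equals $\frac12-t$ on $(0,1)$.

\begin{proposition}\label{prop:surface}
For every tuple $v$ in $\ZZ^2$,
\[
\sum_{g\geq0}u^{2g}\m_g(v)=\int_{[0,1]^N}\prod_{j<k}q^{(v_j\wedge v_k)B(t_k-t_j)}\,dt_1\cdots dt_N.
\]
The series $\m(\mathbf n)-1$ has no terms which are constant or linear in $\mathbf n$.
\end{proposition}

\begin{proof}
On $(-1,1)$ we have $B(t)=\frac12\operatorname{sgn}(t)-t$. If $v$ is balanced then $\sum_{j<k}(v_j\wedge v_k)(t_k-t_j)=0$, so the integral is the right hand side of \eqref{eq:KSU}.

Expand the integral in $u$. The coefficient of $u^e$ is a sum over graphs with $e$ edges, whose vertices carry distinct labels from $\{1,\dots,N\}$. Since $B$ has mean zero, graphs with a vertex of valency one do not contribute. In every other graph, each vector which appears has degree at least two. The coefficient is therefore a polynomial in the $p_\alpha$ with $|\alpha|\geq2$, and Lemma \ref{lem:poly} gives the formula. The two ends of an edge must carry different vectors $b\neq b'$, so for $e>0$ each term is divisible by some $n_bn_{b'}$.
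\end{proof}

\section{Precise statement of main theorems}\label{sec:statement}

A \emph{complete ring} is a commutative $\QQ$-algebra $R$ which is complete and separated for a multiplicative filtration by ideals $R=F^0\supset F^1\supset\cdots$. We extend the filtration to $R[[u]]$ by placing $u$ in $F^1$. Elements of $F^1$ are called \emph{small}. Polynomials, rational functions and Laurent series in $z$ are always understood modulo each $F^k$. We write $[f]_+$ for the polynomial part of a rational function, or the non-negative part of a Laurent series.

\subsection{Toric varieties}
Let $X$ be a smooth toric variety which is semi-projective, meaning projective over an affine variety and having a fixed point of the torus $T$. Let $K$ be an algebraic closure of the fraction field of $H_T^\star(\mathsf{pt})$. Restriction to the fixed points identifies $H_X=H_T^\star(X)\otimes K$ with a direct sum of copies of $K$.

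\subsubsection{Invariants}
For a small polynomial $\bt(z)$ with values in $H_X$, define
\[
J_X(\bt)=z+\bt(-z)+\sum_{g,n,d}\frac{u^{2g}Q^d}{n!}\,\ev_{0\star}\bigg(\frac{(-1)^g\lambda_g}{z-\psi_0}\prod_{i=1}^n\ev_i^\star\bt(\psi_i)\cap[\Mbar_{g,n+1}(X,d)]^{\mathrm{vir}}\bigg).
\]

\subsubsection{The hypergeometric series}
Let $b_1,\dots,b_m$ be the ray generators and $D_1,\dots,D_m$ the equivariant divisor classes. Let $\Psi_i$ be the piecewise linear function on the fan with $\Psi_i(b_j)=\delta_{ij}$. Set $y_{b_i}=e^{t_i}$ and treat the other $y_b$ as formal variables. Our ground ring is $K[[Q,t,y]]$, filtered by powers of its maximal ideal.

The sum \eqref{eq:I} runs over $\ell\in\ZZ^S$ with $\sum_b\ell_bb=0$. The curve class $d(\ell)$ is defined by $D_i\cdot d(\ell)=\sum_b\ell_b\Psi_i(b)$. It lies in the Mori cone whenever the summand is non-zero.

\begin{theorem}[Theorem \ref{thm:A}]\label{thm:Aprecise}
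Define $\bt$ by $[I_X]_+=z+\bt(-z)$. Then $J_X(\bt)=I_X$. Moreover, modulo any $F^k$, every small polynomial $\bt$ over a complete $K[[Q]]$-algebra arises by choosing $S$ and substituting small elements for the variables $t_i$ and $y_b$.
\end{theorem}

We will use the known case $u=0$ of the first assertion. It is the mirror theorem for the extended $I$-function \cite{CCIT,Iri}.

\subsection{Landau--Ginzburg models}
\subsubsection{Stationary phase}\label{sec:asym}
Let $W\in R[[\xi_1,\dots,\xi_r]]$ have a critical point at the origin with Hessian matrix $h$. Write $W_{\geq3}$ for the sum of its terms of degree at least three. For a symmetric matrix $G$ and an amplitude $a\in R[[\xi]]((z))[[u]]$, set
\[
\langle a\rangle_G=\exp\Big(-\frac z2\sum_{j,k}G_{jk}\partial_j\partial_k\Big)\big(a\,e^{W_{\geq3}/z}\big)\Big|_{\xi=0}\in R((z))[[u]].
\]
If $\det h$ is a unit with a chosen square root, define
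\[
\Asym\big(a\,e^{W/z}d\xi\big)=(\det h)^{-1/2}\langle a\rangle_{h^{-1}}.
\]
This is the formal expansion of $(-2\pi z)^{-r/2}\int a\,e^{W/z}d\xi$ with the factor $e^{W(0)/z}$ removed. We use two standard properties of formal Gaussian integrals, compare \cite[Section 6]{CCIT2}.
\begin{enumerate}[({A}1)]
\item $\Asym$ does not depend on the coordinates, and it vanishes on exact forms.
\item Let $W'-W$ be small. Expanding $a\,e^{W'/z}d\xi$ with phase $W$ gives $e^{c/z}$ times its expansion at the critical point of $W'$. Here $c$ is the difference of the critical values, which is small.
\end{enumerate}

\subsubsection{Mirrors}
A power series $\bt(z)$ is \emph{admissible} if its coefficients of $z^0$ and $z^1$ are small. Let $\Omega$ be a cohomological field theory with unit $\mathbf 1$ on a complex vector space $V$, with dual bases $\phi_a$ and $\phi^a$. For admissible $\bt$ define
\[
J_\Omega(\bt)=z\mathbf1+\bt(-z)+\sum_{g,n,a}\frac{u^{2g}}{n!}\,\phi^a\int_{\Mbar_{g,n+1}}\frac{(-1)^g\lambda_g}{z-\psi_0}\,\Omega_{g,n+1}\big(\phi_a,\bt(\psi_1),\dots,\bt(\psi_n)\big).
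\]
The sum converges for dimension reasons. We consider two situations.

\begin{enumerate}[(a)]
\item The theory $\Omega$ is semisimple. Use its idempotents as a basis, write $1/\Delta_i$ for their squared lengths, and let $L(z)$ be the inverse of its $R$-matrix \cite{Tel,PPZ}. We are given a smooth affine surface $Y$ with symplectic form $\sigma$, and a function $W$ whose critical points $p_i$ are non-degenerate and indexed by the idempotents. We are also given a linear map $\omega\colon V\to\Omega^2(Y)[[z]]$ with $\omega(\mathbf1)=\sigma+O(z)$ and
\begin{equation}\label{eq:mirror}
\Asym_{p_i}\big(e^{W/z}\omega(\phi)\big)=\Delta_i^{-1/2}\big(L(-z)\phi\big)_i.
\end{equation}
We let $\star$ be any bidifferential star product on $Y$ with $f\star g-g\star f=iu\{f,g\}+O(u^2)$.
\item The polynomial $W$ on $Y=\CC^2$ is weighted homogeneous with an isolated singularity. The theory $\Omega$ is homogeneous, and its genus zero part is the Frobenius structure of a homogeneous primitive form of $W$. The primitive form supplies a frame $\omega$ of the Brieskorn lattice, in which $\sigma=\omega(\mathbf1)$ is a constant form. We let $\star$ be the Moyal product, normalised as in (a).
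\end{enumerate}

In both cases, each form $\alpha\in\Omega^2(Y)((z))$ is congruent modulo the image of $zd+dW\wedge$ to $\omega([\alpha])$ for a unique $[\alpha]\in V((z))$.

\subsubsection{Heat traces}
A star product has a canonical trace density $\tau=\sigma+O(u)$, see \cite{Fed,NT}. Its defining property concerns local equivalences $U=1+O(u)$ from $\star$ to the Moyal product in Darboux coordinates. For any such $U$, the form $U(f)\sigma-f\tau$ is $d$ of a differential operator applied to $f$.

Let $R$ be a complete $\CC$-algebra with $R/F^1=\CC$. Let $\mathsf H$ be a function on $Y$ with coefficients in $R[[u]]$ such that $\mathsf H-W$ is small. Define
\[
\Tr(\mathsf H)=z\big[e^{-W/z}\exp_\star(\mathsf H/z)\,\tau\big].
\]
We check in Section \ref{sec:heat} that the form in brackets is polynomial in $z^{-1}$ modulo each $F^k$.

\begin{theorem}[Theorem \ref{thm:C}]\label{thm:Cprecise}
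In situation (a) or (b), define $\bt$ by $[\Tr(\mathsf H)]_+=z\mathbf1+\bt(-z)$. Then $J_\Omega(\bt)=\Tr(\mathsf H)$. As $\mathsf H$ varies, $\bt$ takes every value in its class modulo $F^1$, up to any prescribed order in the filtration and in $z$.
\end{theorem}

\begin{remark}
After rescaling, situation (b) includes Witten's spin classes and the two variable FJRW theories covered by the mirror theorem of \cite{HLSW}. For $W=x^k+y^2$, the quantised potential is the anharmonic oscillator.
\end{remark}

\section{Bohr--Sommerfeld sums and trees}\label{sec:BS}

We describe the $J$-function of a point, and then the effect of summing over trees.

\subsection{Bohr--Sommerfeld sums}
Let $R$ be a commutative $\QQ$-algebra. Let $E\in R[[A,u]]$ have no constant term, and suppose that $E'=\partial_AE$ is invertible. Integration by parts suggests the definition
\[
G_E(s)=\int_s^\infty e^{-E/z}\,dA:=e^{-E(s)/z}\sum_{k\geq0}z^{k+1}\Big(\frac1{E'(s)}\,\partial_s\Big)^k\frac1{E'(s)}.
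\]
This series satisfies $\partial_sG_E=-e^{-E(s)/z}$.

\begin{definition}
The \emph{Bohr--Sommerfeld sum} of $E$ is
\[
\mathsf S_E=\frac{u\partial_s/2}{\sinh(u\partial_s/2)}\,G_E(s)\Big|_{s=0}\in R((z))[[u]].
\]
It is the Euler--Maclaurin expansion of \eqref{eq:BSintro}. Write $\cB(R)$ for the set of these series.
\end{definition}

\begin{lemma}\label{lem:B}
The sets $\cB(R)$ are preserved by ring homomorphisms and have the following properties.
\begin{enumerate}[(1)]
\item If $f(z,u)\in\cB(R)$ and $c\in R^\times$, then $c^{-1}f(z,cu)$ and $-f$ lie in $\cB(R)$.
\item Let $R\subset R'$ and $f\in\cB(R')$. If $f$ has coefficients in $R$ and its coefficient of $zu^0$ is a unit of $R$, then $f\in\cB(R)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), replace $E(A,u)$ by $E(cA,cu)$ or by $E(-A,u)$.

For (2), write $f=\mathsf S_E$ and $E=\sum_ku^kE_k$. If $A=\sum_ja_jE_0^j$ is the series inverse to $E_0$, then $f|_{u=0}=\sum_jj!\,a_jz^j$. Hence $E_0$ has coefficients in $R$. For $k>0$, the coefficient of $u^k$ in $f$ is
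\[
-z^{-1}\int_0^\infty E_k\,e^{-E_0/z}\,dA
\]
plus an expression in $E_0,\dots,E_{k-1}$. The displayed map $R[[A]]\to R[[z]]$ is triangular with units on the diagonal. By induction $E_k$ has coefficients in $R$.
\end{proof}

\subsection{The theory of a point}
Let $R$ be a complete ring and let $\Delta\in R$ be the square of a unit. For admissible $\bt\in R[[u,z]]$, put
\[
J_\Delta(\bt)=z+\bt(-z)+\sum_{g,n}\frac{(-u^2\Delta)^g}{n!}\int_{\Mbar_{g,n+1}}\frac{\lambda_g}{z-\psi_0}\prod_{i=1}^n\bt(\psi_i).
\]
Write $\cL_\Delta(R)$ for the set of values of $J_\Delta$.

\begin{proposition}\label{prop:point}
A Laurent series $f$ lies in $\cL_\Delta(R)$ if and only if $f\equiv z+O(z^2)$ modulo $F^1$ and
\[
\Delta^{-1/2}e^{-c/z}f\in\cB(R)
\]
for some small $c\in R$.
\end{proposition}

\begin{proof}
By rescaling $u$ and applying Lemma \ref{lem:B}(1), we may assume $\Delta=1$. The $\lambda_g$ formula \cite{FP} states that
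\begin{equation}\label{eq:lambdag}
\int_{\Mbar_{g,n}}\lambda_g\prod_{i=1}^n\psi_i^{k_i}=\beta_g\int_{\Mbar_{0,n+2g}}\prod_{i=1}^n\psi_i^{k_i},\qquad\sum_{g\geq0}\beta_gx^{2g}=\frac{x/2}{\sin(x/2)}.
\end{equation}
Let $J^0$ be the genus zero part of $J_1$, including the terms $z+\bt(-z)$. Then \eqref{eq:lambdag} gives
\begin{equation}\label{eq:EM}
J_1(\bt)=\frac{u\partial_s/2}{\sinh(u\partial_s/2)}\,J^0(\bt-s)\Big|_{s=0}.
\end{equation}
The values of $J^0$ are the series $ze^{w/z}a(z)$, where $a$ is a power series and both $w$ and $a(0)-1$ are small \cite{Giv04}. By the inversion used in Lemma \ref{lem:B}, these are exactly the series $e^{c/z}G_E(0)$ with $c$ and $E'(0)-1$ small.

Suppose $e^{c/z}G_E(0)=J^0(\bt)$, and regard $s$ as a small variable. Then $e^{c/z}G_E(s)$ is also a value of $J^0$. Its derivative in $s$ is $-e^{(c-E(s))/z}$, whose non-negative part is $-1$. It is therefore equal to $J^0(\bt-s)$. Now \eqref{eq:EM} says that $J_1(\bt)=e^{c/z}\mathsf S_E$.
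\end{proof}

\begin{lemma}\label{lem:rigid}
Let $k\geq1$. If two elements of $\cL_\Delta(R)$ agree modulo $F^k$, then their polar parts agree modulo $F^{k+1}$.
\end{lemma}

\begin{proof}
Their arguments $\bt$ and $\bt'$ agree modulo $F^k$. Modulo $F^{k+1}$, the difference of the polar parts is a sum of integrals over $\Mbar_{0,n+2}$. Each has one insertion of $\bt-\bt'$ and $n$ insertions divisible by $\psi^2$. These vanish because $2n>n-1$.
\end{proof}

\subsection{Sums over trees}
Let $L(z)=1+L_1z+\cdots$ be a series of $\QQ$-linear endomorphisms of $R$ which preserve the filtration, and let $\bt$ be admissible. Consider stable trees with one root leg and any number of unordered input legs. We evaluate such a tree from the inputs towards the root.
\begin{enumerate}[(1)]
\item An input leg carries $L(\psi)\bt(\psi)$.
\item A vertex may have any number of additional unordered legs, each carrying $\psi(1-L(\psi)1)$. A vertex of genus $g$ multiplies its incoming elements and integrates against $(-u^2\Delta)^g\lambda_g$.
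\item An edge applies $\big(1-L(\psi)L(-\psi')^{-1}\big)/(\psi+\psi')$, where $\psi$ is on the side of the root.
\item The root leg applies $L(-\psi_0)^{-1}/(z-\psi_0)$.
\end{enumerate}
Let $J_{\Delta,L}(\bt)$ be $z+\bt(-z)$ plus the sum over all trees, each weighted by $1/|\mathsf{Aut}|$. These rules are the compact type part of Givental's action, in the form of \cite[Section 2]{PPZ}.

\begin{lemma}\label{lem:tree}
The series $L(-z)J_{\Delta,L}(\bt)$ lies in $\cL_\Delta(R)$.
\end{lemma}

\begin{proof}
Write $\{\varphi(\psi_0)\}$ for the sum over trees with the operator in (4) replaced by $\varphi(\psi_0)$. The sum of everything which can enter a vertex along one half-edge is the admissible series
\[
\tilde\bt(\psi)=L(\psi)\bt(\psi)+\psi\big(1-L(\psi)1\big)+\bigg\{\frac{1-L(\psi)L(-\psi_0)^{-1}}{\psi+\psi_0}\bigg\}.
\]
A vertex which is stable only because of its additional legs contributes zero, for dimension reasons. Decomposing each tree at its root vertex therefore gives
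\[
J_\Delta(\tilde\bt)=z+\tilde\bt(-z)+\Big\{\frac1{z-\psi_0}\Big\}.
\]
On substituting the formula for $\tilde\bt(-z)$, the right hand side becomes
\[
L(-z)\bigg(z+\bt(-z)+\Big\{\frac{L(-\psi_0)^{-1}}{z-\psi_0}\Big\}\bigg)=L(-z)J_{\Delta,L}(\bt).\qedhere
\]
\end{proof}

\section{Double ramification cycles and stationary phase}\label{sec:DR}

Introduce variables $W_\beta$ for $\beta\in\NN^r$, standing for the derivatives $\partial^\beta W$ of a function $W=W_0$. Let $P_\alpha$ be the derivation with $P_\alpha W_\beta=W_{\alpha+\beta}$. These derivations commute. Those with $|\alpha|=1$ are the total derivatives $\partial_1,\dots,\partial_r$. Substituting $P_\alpha$ for $p_\alpha$ defines an operator
\[
\mathsf M=\sum_{g\geq0}u^{2g}z^{(r-2)g}\,\m_g(P).
\]
The expression $\mathsf Me^{W/z}$ can be evaluated on any function $W$. This section proves the following local statement.

\begin{proposition}\label{prop:key}
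Let $W\in R[[\xi_1,\dots,\xi_r]]$ have a critical point at the origin, whose Hessian determinant is the square of a unit. Then
\[
\Asym\big(z\,\mathsf Me^{W/z}\,d\xi\big)\in\cB(R).
\]
\end{proposition}

\subsection{The exponential of the theta divisor}
Let $\hat R$ be the completion of $\QQ[\mu,W_\beta]$ with respect to the degree in the variables $W_\beta$. Put $\nabla=\frac\mu2\sum_j\partial_j^2$ and define
\begin{equation}\label{eq:K}
\mathsf K=z\sum_{g\geq0}\sum_{k=0}^{rg}u^{2g}\mu^kz^{k-2g}\,\theta_{g,k}(P)\,e^{W/z}=ze^{W/z}\sum_{g\geq0}u^{2g}a_g.
\end{equation}
Here $a_0=1$, and $a_g\in\QQ[\mu,W_\beta,z^{\pm1}]$ has degree at most $rg$ in $\mu$.

\begin{lemma}\label{lem:K}
The series $e^{-z\nabla}\mathsf K$ lies in $\cL_1(\hat R)$.
\end{lemma}

\begin{proof}
For a polynomial $\theta(v_1,\dots,v_N)$, define $\theta[W]$ by replacing each monomial $v_1^{\beta_1}\cdots v_N^{\beta_N}$ with $W_{\beta_1}\cdots W_{\beta_N}$. Then $(p_\alpha\theta)[W]=P_\alpha(\theta[W])$, and so
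\[
\theta_{g,k}(P)\,e^{W/z}=\sum_{N\geq0}\frac{\theta_{g,k}(v_1,\dots,v_N)[W]}{N!\,z^N}.
\]
By \eqref{eq:nilp} we have $\theta_{g,k}=0$ for $k>rg$. Summing over stable $(g,N+1)$, we obtain
\[
\mathsf K=z+W+\sum_{g,N}\frac{(-u^2)^g}{N!}\bigg(\int_{\Mbar_{g,N+1}}\frac{\lambda_g\,e^{\mu\Theta(v)}}{z-\psi_0}\bigg)[W].
\]
Now substitute \eqref{eq:exptheta} and root each tree at the marking $0$. The factor $\mu|v_e|^2/2$ acts as $\nabla$ on the product of the inputs lying beyond the edge $e$. The same holds for the legs. Since $\nabla1=0$, we find $\mathsf K=J_{1,L}(W)$ with $L(z)=e^{z\nabla}$. Lemma \ref{lem:tree} now applies.
\end{proof}

\subsection{Passing to the limit}
\begin{proof}[Proof of Proposition \ref{prop:key}]
In the series of Lemma \ref{lem:K}, set $W_\beta=0$ for $|\beta|\leq1$. This amounts to evaluating at the critical point $\xi=0$ of $W(\xi)=\sum_{|\beta|\geq2}W_\beta\xi^\beta/\beta!$. Let $h$ be the Hessian matrix and put $G=\mu(1+\mu h)^{-1}$. Absorbing the quadratic part of $W$ into the Gaussian kernel of $e^{-z\nabla}$ gives
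\[
e^{-z\nabla}\mathsf K\,\big|_{\xi=0}=\det(1+\mu h)^{-1/2}\,z\sum_{g\geq0}u^{2g}\langle a_g\rangle_G.
\]
By Proposition \ref{prop:point}, this equals $e^{c/z}\mathsf S_E$ for some $c$ and $E$. At $u=0$, both the displayed series and $\mathsf S_E$ are $z$ times an invertible power series. Hence $c=0$. By Lemma \ref{lem:B}(1),
\[
f=z\sum_{g\geq0}u^{2g}\det(1+\mu h)^{-g}\langle a_g\rangle_G
\]
is a Bohr--Sommerfeld sum.

The coefficient of $zu^0$ in $f$ is $1$, and all its coefficients lie in the subring
\[
R_1=\QQ[\mu,W_\beta:|\beta|\geq2]\big[\det(1+\mu h)^{-1}\big].
\]
By Lemma \ref{lem:B}(2), $f$ is a Bohr--Sommerfeld sum over $R_1$, and hence over its fraction field. Put $\nu=1/\mu$. Then
\[
G=(\nu+h)^{-1},\qquad\det(1+\mu h)^{-g}a_g=\det(\nu+h)^{-g}\,\nu^{rg}a_g.
\]
As $a_g$ has degree at most $rg$ in $\mu$, the coefficients of $f$ also lie in
\[
R_2=\QQ[\nu,W_\beta:|\beta|\geq2]\big[\det(\nu+h)^{-1}\big].
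\]
A second application of Lemma \ref{lem:B}(2) shows that $f\in\cB(R_2)$.

Map $R_2$ to $R$ by sending $\nu$ to $0$ and $W_\beta$ to the derivatives of the given function. Only the terms with $k=rg$ in \eqref{eq:K} survive. After rescaling $u$ by $\sqrt{\det h}$ as in Lemma \ref{lem:B}(1), we conclude that
\[
\Asym\Big(z\sum_{g\geq0}u^{2g}z^{(r-2)g}\,\theta_{g,rg}(P)\,e^{W/z}\,d\xi\Big)\in\cB(R).
\]
Finally, $\theta_{g,rg}(P)-\m_g(P)$ lies in the ideal generated by the total derivatives $\partial_j$. By (A1) it contributes zero.
\end{proof}

\section{Completing the proof of Theorem \ref{thm:A}}\label{sec:toric}

Throughout this section $R=K[[Q,t,y]]$. For a fixed point $p$ with tangent weights $w_1,\dots,w_r$, put
\[
e_p=\prod_{j=1}^rw_j,\qquad\gamma_p(z)=\exp\bigg(-\sum_{j=1}^r\sum_{k\geq1}\frac{B_{2k}}{2k(2k-1)}\Big(\frac z{w_j}\Big)^{2k-1}\bigg),
\]
where $B_{2k}$ are the Bernoulli numbers. Write $f_p$ for the restriction of a class $f$ to $p$.

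\subsection{Localisation}
The following is the $\lambda_g$ version of the genus zero analysis in \cite{Brown,CCIT}.

\begin{proposition}\label{prop:loc}
For small $\bt$, the series $f=J_X(\bt)$ has the following properties.
\begin{enumerate}[(L1)]
\item Away from $0$ and $\infty$, the poles of $f_p$ are simple. They lie at $z=-w/k$, where $k\geq1$ and $w$ is the weight at $p$ of an invariant curve $C$ joining $p$ to a fixed point $p'$.
\item There are constants $c_{p,p',k}\in K$, independent of $u$ and $\bt$, such that
\[
\operatorname{Res}_{z=-w/k}f_p\,dz=c_{p,p',k}\,Q^{k[C]}\,f_{p'}(-w/k).
\]
\item The Laurent expansion of $\gamma_pf_p$ at $z=0$ lies in $\cL_{e_p}(R)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Apply virtual localisation \cite{GP}. If the graph of a fixed locus has a loop, then the Hodge bundle has an equivariantly trivial quotient and $\lambda_g$ vanishes. On a tree, the factor $(-u^2)^g\lambda_g$ is the product of the corresponding factors at the vertices. So only trees contribute, and their contributions factor at each node exactly as in genus zero.

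Suppose first that the marking $0$ lies over $p$ on a degree $k$ cover of $C$. Then $\psi_0=-w/k$, which gives a simple pole. Remove this component. The smoothing of the node over $p'$ contributes $1/(-w/k-\psi)$, so the sum over the remaining trees is $f_{p'}(-w/k)$. The terms $z$ and $\bt(-z)$ of $f_{p'}$ account for an unmarked and a marked end of the component. The removed component contributes the same constant as in genus zero.

Otherwise the marking $0$ lies on a contracted stable curve, where $\psi_0$ is nilpotent. These terms have poles only at $z=0$. This proves (L1) and (L2).

Let $\tilde\bt(-z)$ be the sum of $\bt_p(-z)$ and the terms of the first kind, expanded at $z=0$. A branch attached to a contracted curve contributes a term of the first kind evaluated at $z=-\psi$. Hence
\[
f_p=z+\tilde\bt(-z)+\sum_{g,n}\frac{(-u^2)^g}{n!}\int_{\Mbar_{g,n+1}}\frac{\lambda_g\,e(\mathbb E^\vee\otimes T_pX)}{z-\psi_0}\prod_{i=1}^n\tilde\bt(\psi_i).
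\]
Mumford's formula \cite{Mum} expresses $e_p^{-g}e(\mathbb E^\vee\otimes T_pX)$ as Givental's graph sum in rank one with leg factor $L(\psi)=\gamma_p(-\psi)$, see \cite{Giv01}. Thus $f_p=J_{e_p,L}(\tilde\bt)$, and Lemma \ref{lem:tree} gives (L3).
\end{proof}

\begin{lemma}\label{lem:unique}
Let $f$ and $f'$ be congruent to $z$ modulo $F^1$ and satisfy (L1)--(L3). If $[f]_+=[f']_+$ then $f=f'$.
\end{lemma}

\begin{proof}
Suppose that $f-f'\in F^k$ with $k\geq1$, and reduce modulo $F^{k+1}$. By (L1) and (L2), the difference has no finite pole other than $0$, since $Q^{[C]}$ is small. By (L3) and Lemma \ref{lem:rigid}, it has no pole at $0$. It vanishes at infinity, so it is zero.
\end{proof}

\subsection{The refined $I$-function}
Write $I^0=I_X|_{u=0}$. The operator $y_b\partial_{y_b}$ acts on the summand of \eqref{eq:I} by $\ell_b+D_b/z$. Therefore
\begin{equation}\label{eq:MI}
I_X=\sum_{g\geq0}u^{2g}z^{(r-2)g}\,\m_g(\mathsf P)\,I^0,\qquad\mathsf P_\alpha=\sum_{b\in S}b^\alpha\,y_b\partial_{y_b}.
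\end{equation}

\begin{proposition}\label{prop:I}
The series $I_X$ satisfies (L1)--(L3).
\end{proposition}

\begin{proof}
By the genus zero mirror theorem and Proposition \ref{prop:loc} at $u=0$, the series $I^0$ satisfies (L1) and (L2). These conditions are linear. They are preserved by the derivations $\mathsf P_\alpha$ and by multiplication by powers of $z$. So they hold for $I_X$ by \eqref{eq:MI}.

For (L3), fix $p$ and number the rays so that $b_1,\dots,b_r$ generate its cone. Write $b=\sum_jb^jb_j$ and $x^b=\prod_jx_j^{b^j}$. For $b\in S$, let $d_b$ be the curve class of the relation $b-\sum_jb^jb_j=0$. Introduce coordinates by $x_j=w_je^{\xi_j}$ and define
\[
W^0=\sum_{j=1}^r(x_j-w_j\xi_j),\qquad W=\sum_{b\in S}Q^{d_b}y_bx^b-\sum_{j=1}^rw_j\xi_j.
\]
The difference $W-W^0$ is small. Stirling's formula and integration by parts give
\begin{equation}\label{eq:gamma}
\Asym\big(x^be^{W^0/z}d\xi\big)=e_p^{-1/2}\,\gamma_p(z)\prod_{j=1}^r\frac{\prod_{c\leq0}(w_j+cz)}{\prod_{c\leq-b^j}(w_j+cz)}\qquad(b\in\ZZ^r).
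\end{equation}
At $p$ we have $D_j=w_j$ for $j\leq r$, and the other $D_b$ vanish. So only relations with $\ell_b\geq0$ for $b\notin\{b_1,\dots,b_r\}$ contribute to $I_p^0$. Expand $e^{(W-W^0)/z}$, apply \eqref{eq:gamma}, and sum the binomial series in each $e^{t_j}-1$ with $j\leq r$. The result is the Laurent expansion
\begin{equation}\label{eq:osc}
\gamma_pI^0_p=e_p^{1/2}\,\Asym\big(z\,e^{(W-W^0)/z}\cdot e^{W^0/z}d\xi\big),
\end{equation}
where the right hand side has phase $W^0$.

This phase does not involve $t$ or $y$, so we may apply $\mathsf P_\alpha$ under $\Asym$. By (A1) we may also return to the coordinates dual to the standard basis of $\ZZ^r$. For $|\alpha|\geq2$ we then have $\mathsf P_\alpha W=\partial^\alpha W$, because $\partial^\alpha$ kills the linear term of $W$. Thus $\mathsf P_\alpha$ acts on $W$ and its derivatives as $P_\alpha$. Combining \eqref{eq:MI}, \eqref{eq:osc} and (A2), we find
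\[
\gamma_p(I_X)_p=e_p^{1/2}\,e^{c/z}\,\Asym\big(z\,\mathsf Me^{W/z}d\xi\big).
\]
Here $c$ is small and the expansion is taken at the critical point of $W$. The left hand side is $z+O(z^2)$ modulo $F^1$. Propositions \ref{prop:key} and \ref{prop:point} now give (L3).
\end{proof}

\subsection{Finishing the proof}
\begin{proof}[Proof of Theorem \ref{thm:Aprecise}]
We have $I_X\equiv z$ modulo $F^1$, so $\bt$ is small. The series $I_X$ and $J_X(\bt)$ have the same polynomial part. They are equal by Propositions \ref{prop:loc} and \ref{prop:I} and Lemma \ref{lem:unique}.

For the second assertion, change $y_b$ by an element $\epsilon\in F^k$, where $k\geq1$. Modulo $F^{k+1}$, the polynomial $\bt(-z)$ changes by $\epsilon$ times
\[
\phi_b=\prod_{i=1}^m\ \prod_{c=0}^{\Psi_i(b)-1}(D_i-cz).
\]
Let $b_1,\dots,b_r$ generate the cone of $p$ and take $b=(a+1)b_1+b_2+\dots+b_r$ with $a\geq0$. Then $\phi_b$ is supported at $p$ and has degree exactly $a$ in $z$. These classes form a $K$-basis of $H_X[z]$. Successive approximation gives any small $\bt$, using finitely many $b$ at each stage.
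\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:B}]
A rational surface is an iterated blow-up of $\PP^2$ or of a Hirzebruch surface. Moving the centres to torus fixed points deforms it to a toric surface. Its invariants are then non-equivariant limits of those computed by Theorem \ref{thm:A}. By Lemma \ref{lem:poly}, the multiplier is determined by \eqref{eq:KSU}.

Now let $X$ be a toric del Pezzo surface. Take $S$ to be the set of ray generators and put $t=0$. The summand of $I_X$ in class $d$ is homogeneous of degree $1-c_1\cdot d$ in $z$ and the $D_i$. It is therefore $O(z^{-1})$ if $c_1\cdot d\geq2$. If $c_1\cdot d=1$, then some $D_i\cdot d$ is negative, so the summand is divisible by $D_i$ and is again $O(z^{-1})$. For $d=0$, Proposition \ref{prop:surface} gives $z\,\m(D/z)=z+O(z^{-1})$. Hence $\bt=0$.
\end{proof}

\section{Heat traces and the proof of Theorem \ref{thm:C}}\label{sec:heat}

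Put $\mathsf H_0=\mathsf H|_{u=0}$. The series $a(s)=e^{-s\mathsf H_0}\exp_\star(s\mathsf H)$ satisfies $a(0)=1$ and
\[
\partial_sa=e^{-s\mathsf H_0}\big(\mathsf H\star(e^{s\mathsf H_0}a)\big)-\mathsf H_0a.
\]
The operator on the right is $O(u)$, and at each order in $u$ it is polynomial in $s$. So $a(s)$ is polynomial in $s$ at each order in $u$. Since $\mathsf H_0-W$ is small, $\Tr(\mathsf H)$ is well defined.

\subsection{Birkhoff normal form}
The next statement is a formal version of the Bohr--Sommerfeld rule at the bottom of a well, compare \cite{Sjo,CdV}.

\begin{proposition}\label{prop:heat}
At a non-degenerate critical point of $\mathsf H_0$,
\[
\Asym\big(z\exp_\star(\mathsf H/z)\,\tau\big)\in\cB(R).
\]
\end{proposition}

\begin{proof}
Subtract the critical value. The classical Birkhoff normal form gives formal Darboux coordinates in which $\mathsf H_0=-E_0(\mathsf a)$, where $\mathsf a=\frac12(\xi_1^2+\xi_2^2)$ and $E_0'$ is a unit. Choose an equivalence from $\star$ to the Moyal product in these coordinates.

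We have
\[
R[[\xi]]=R[[\mathsf a]]\oplus\{\mathsf H_0,R[[\xi]]\}.
\]
For $k\geq1$, the equivalence $\exp(u^{k-1}\operatorname{ad}_\star g)$ changes $\mathsf H$ by $iu^k\{g,\mathsf H_0\}$ modulo $u^{k+1}$. Applying these successively, we arrange that $\mathsf H=-E(\mathsf a)$ for some $E\in R[[A,u]]$, where powers of $\mathsf a$ are Moyal powers. By the defining property of $\tau$ and (A1), it suffices to treat this case with $\tau=\sigma$.

For $E=cA$, Mehler's formula gives
\[
\exp_\star(-c\,\mathsf a/z)=\frac1{\cosh(uc/2z)}\exp\Big(-\frac{2\mathsf a}u\tanh\frac{uc}{2z}\Big).
\]
Its Gaussian integral is
\[
\Asym\big(z\exp_\star(-c\,\mathsf a/z)\,\sigma\big)=\frac u{2\sinh(uc/2z)}=\mathsf S_{cA}.
\]
In general write $E=cA+\tilde E$ with $\tilde E\in(A^2,u)$, and regard $c$ as an independent variable. The operator $-z\partial_c$ inserts a Moyal factor $\mathsf a$ on the left, and a factor $A$ in the integrand defining $\mathsf S_{cA}$. Apply $\exp\big(-\tilde E(-z\partial_c)/z\big)$ to both sides. At each order in $u$ this converges $z$-adically, and it gives $\Asym\big(z\exp_\star(\mathsf H/z)\,\sigma\big)=\mathsf S_E$.
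\end{proof}

\subsection{Finishing the proof}
\begin{proof}[Proof of Theorem \ref{thm:Cprecise}]
Consider situation (a), and regard $\Delta=(\Delta_i)$ as an element of the algebra $V$. By Teleman's theorem \cite{Tel}, $\Omega$ is given by Givental's graph sum. After multiplication by $\lambda_g$ only trees remain, so $J_\Omega=J_{\Delta,L}$. Lemma \ref{lem:tree} gives
\[
L(-z)J_\Omega(\bt)\in\cL_\Delta(V\otimes R).
\]

Let $f=\Tr(\mathsf H)$. Modulo $F^1$ we have $f\equiv z[\sigma]=z\mathbf1+O(z^2)$, so $\bt$ is admissible and $f\equiv J_\Omega(\bt)$. By \eqref{eq:mirror}, (A1), (A2) and Proposition \ref{prop:heat},
\[
\Delta_i^{-1/2}\big(L(-z)f\big)_i\in e^{c_i/z}\,\cB(R)
\]
for some small $c_i$. Hence $L(-z)f\in\cL_\Delta(V\otimes R)$ by Proposition \ref{prop:point}. Suppose that $f-J_\Omega(\bt)\in F^k$. By Lemma \ref{lem:rigid}, this difference has no polar part modulo $F^{k+1}$. Its non-negative part is zero by the definition of $\bt$. By induction $f=J_\Omega(\bt)$.

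Now consider situation (b). Let $W_s$ be the universal unfolding of $W$ over $\CC[[s]]$, where $s$ denotes flat coordinates. Let $\omega_s$ be the frame given by the primitive form and $\Omega_s$ the shifted theory. After a change of the coordinates on $Y$ which is the identity at $s=0$, we may assume that $\omega_s(\mathbf1)=\sigma+O(z)$. Put $\mathsf H_s=W_s+(\mathsf H-W)$. The Brieskorn lattice is free with frame $\omega_s$, so both sides of
\begin{equation}\label{eq:family}
\Tr(\mathsf H_s)=J_{\Omega_s}(\bt_s)
\end{equation}
have coefficients in $\CC[[s]]$.

It suffices to check \eqref{eq:family} over an algebraic closure of the fraction field of $\CC[[s]]$. There $W_s$ has non-degenerate critical points. The stationary phase expansions of $\omega_s$ give the homogeneous $R$-matrix of the Frobenius structure \cite{Giv01,Mil}. By Teleman's uniqueness theorem for homogeneous semisimple theories \cite[Theorem 1]{Tel}, this is the $R$-matrix of $\Omega_s$. So \eqref{eq:mirror} holds. The proof for situation (a) uses only formal neighbourhoods of the critical points, and it gives \eqref{eq:family}. Now set $s=0$.

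It remains to determine which $\bt$ occur. Changing $\mathsf H$ by $\epsilon g$, with $\epsilon\in F^k$, changes $\bt(-z)$ by $\epsilon[g\sigma]$ modulo $F^{k+1}$. So it suffices to show that the classes $[g\sigma]$, for $g\in\mathcal O(Y)$, are dense in $V[[z]]$. In situation (a), the jets of $g$ at the critical points can be prescribed independently. The jet $\mathsf a^j$ has an expansion of order exactly $z^j$, which proves density. In situation (b), every two-form is exact and $z[d\alpha]=-[dW\wedge\alpha]$. The classes $[g\sigma]$ are therefore closed under multiplication by $z$, and they span $V$ modulo $z$.
\end{proof}

\end{document}
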